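\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mt}{\mathcal M^{\mathrm{trop}}}
\newcommand{\Hb}{\mathcal H}
\newcommand{\Gr}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\GC}{\mathsf G}
\newcommand{\LM}{\mathsf M}
\newcommand{\ZZ}{\mathsf Z}
\newcommand{\BV}{\mathrm{BV}}
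\newcommand{\Com}{\mathrm{Com}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\aug}{aug}

\title{A Madsen--Weiss theorem for tropical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the tropical cohomology ring of the moduli space of tropical curves in degrees that are small compared to the genus. It is freely generated by the $\psi$ classes and the loci of graphs with a vertex of valence $5,7,9,\dots$. The proof also determines the stable rational cohomology of handlebody groups, with the answer announced by Hatcher.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
This paper answers Mumford's question on the stable cohomology of moduli spaces of curves in the tropical setting. Let $\Mt_{g,n}$ be the moduli space of metric graphs with first Betti number $g$ and $n$ legs. Edge lengths are finite and vertices carry no genus. Cross ratios make this space a smooth tropical orbifold, so it has a bigraded tropical cohomology ring $H^{*,*}(\Mt_{g,n})$. We always use rational coefficients.

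Two kinds of tropical cycles are easy to write down. The divisor $\Psi_j$ is the closure of the locus where the $j$-th leg is attached to a four-valent vertex. The cycle $W_m$, of codimension $m-3$, is the closure of the locus of graphs with an $m$-valent vertex. All weights are one.

\begin{mainthm}[Theorem \ref{thm:tropical}]\label{A}
In bidegrees $(p,q)$ with $g\geq 2(p+q)+4$, the natural map
\[
\Q[\Psi_1,\dots,\Psi_n,W_5,W_7,W_9,\dots]\longrightarrow H^{*,*}(\Mt_{g,n})
\]
is an isomorphism. In this range $H^{p,q}=0$ for $p\neq q$, and $W_m=\sum_j\Psi_j^{m-3}$ for even $m$.
\end{mainthm}

Bidegree $(1,1)$ gives tropical versions, up to torsion, of Harer's computation of the Picard group and of Franchetta's conjecture (Corollary \ref{cor:pic}).

Theorem \ref{A} rests on two further results. The first holds in every genus. Let $\Hb_{g,n}$ be the mapping class group of a three-dimensional handlebody of genus $g$ with $n$ marked points on its boundary. Its cohomology is that of a deleted neighborhood of a subvariety of $\Mbar_{g,n}$, and so carries a mixed Hodge structure.

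\begin{mainthm}[Theorem \ref{thm:comparison}]\label{B}
There is an isomorphism of bigraded rings
\[
H^{p,q}(\Mt_{g,n})\cong \gr^W_{2p}H^{p+q}(\Hb_{g,n};\Q),
\]
under which $\Psi_j$ corresponds to $\psi_j$ and $W_{i+3}$ to $\kappa_i$.
\end{mainthm}

\begin{mainthm}[Theorem \ref{thm:handlebody}]\label{C}
In degrees $k$ with $g\geq 2k+4$,
\[
H^*(\Hb_{g,n};\Q)=\Q[\psi_1,\dots,\psi_n,\kappa_2,\kappa_4,\kappa_6,\dots].
\]
\end{mainthm}

Most of the work goes into the upper bound in Theorem \ref{C}, which we prove on the tropical side. Tropical homology is computed by a complex of graphs with a bounded number of special vertices. Deleting these leaves ordinary graphs, whose homology is that of automorphism groups of free groups. Galatius's theorem controls a component of large genus. It says nothing about the components of small genus, whose homology is largely unknown. We show that their contributions cancel.

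The reason is algebraic. Ordinary graphs describe a universal commutative Frobenius algebra, and letting the genus of one component tend to infinity splits off a factor $\Q$ from it. The special vertices behave like differential operators, so they cannot connect this factor to its complement. What remains is a short computation in genus zero.

\subsection{Context and connections}
Three subjects meet here: tropical homology, stable cohomology of moduli spaces, and handlebody groups.

Tropical homology was introduced in \cite{IKMZ}. Mikhalkin \cite{Mi} observed that Outer space is a tropical variety and its quotient a tropical orbifold. We use the description of its affine structure by cross ratios due to Cavalieri, Gross and Markwig \cite{CGM}, who define tropical $\psi$ classes in all genera. Intersection theory on $\Mt_{0,n}$ is well developed; see \cite{KM,GLRS}. In large genus, $H^{0,*}(\Mt_g)=H^*(\Out(F_g))$ is stably trivial by Galatius's theorem \cite{Ga}. We know of no earlier determination of the whole stable ring, nor of a printed conjecture for it.

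For algebraic curves, Madsen and Weiss \cite{MW} proved that the stable ring is $\Q[\kappa_1,\kappa_2,\dots]$. In the ribbon graph model $\kappa_i$ is proportional to the locus of graphs with a $(2i+3)$-valent vertex \cite{Mo}. Odd valences also give the generators in Theorem \ref{A}, but there valence $2i+3$ corresponds to $\kappa_{2i}$.

Hatcher and Wahl \cite{HW} proved homological stability for handlebody groups, and Giansiracusa and Tillmann \cite{GT} showed that the odd $\kappa$ classes vanish rationally on $\Hb_g$. The statement of Theorem \ref{C} is due to Hatcher, who announced that the stable integral homology is that of a component of $Q(BSO(3)_+)$. We recall that Barkan and Steinebrunner have announced an approach through modular operads. We know of no published proof, and use neither announcement.

Our starting point is Giansiracusa's description of handlebody groups by graphs \cite{Gi}, and its realization inside $\M_{g,n}$ by Hainaut and Petersen \cite{HP}, who also consider weights. Borinsky, Br\"uck and Willwacher \cite{BBW} study the weight two part by separating special from ordinary vertices. The link between stabilization and semisimplicity is central to Teleman's work \cite{Te}, and the change of basis in Section \ref{sec:split} is of a kind familiar from Deligne's categories \cite{De}.

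\subsection{Future directions}
Our range is inherited from \cite{HW}, and we do not expect it to be sharp. The argument is rational and does not give the integral form of Hatcher's statement. It also leaves open the cohomology of the compactification by edges of infinite length, whose boundary strata involve small genus.

\subsection{Structure of the paper}
Section \ref{sec:trop} describes $\Mt_{g,n}$ locally, and Section \ref{sec:comp} proves Theorem \ref{B}. Section \ref{sec:graph} sets up the graph complex and contains the genus zero computations. Section \ref{sec:split} proves the cancellation. Theorems \ref{A} and \ref{C} are deduced in Section \ref{sec:stable}.

\subsection{Glossary of notation}
\[
\begin{array}{cl}
\Gr_{g,S}&\text{\S\ref{ss:graphs}; category of stable graphs.}\\
\F^p&\text{Definition \ref{def:coh}; sheaf of tropical $p$-forms.}\\
P_G,\ \vec P_G&\text{\S\ref{ss:local}; nodal curves with smoothing parameters.}\\
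\Hb_g^n&\text{handlebody group fixing $n$ boundary discs pointwise.}\\
\GC(g,S)&\text{Definition \ref{def:GC}; the graph complex.}\\
\LM(N)&\text{Definition \ref{def:M}; the complex of one special vertex.}\\
A,\ A^\bullet&\text{\S\ref{ss:ordinary}; homology of ordinary graphs.}
\end{array}
\]

\section{Tropical moduli spaces}\label{sec:trop}

This section identifies the stalks of tropical forms with the cohomology of explicit varieties. Assume $2g-2+n>0$ and put $d=3g-3+n$.

\subsection{Graphs and cross ratios}\label{ss:graphs}
A \emph{stable graph} of type $(g,S)$ is a finite connected graph with first Betti number $g$, legs labelled by $S$, and all valences at least three. Write $E(G)$ for its edges and $H(v)$ for the half-edges at $v$, legs included. A morphism in the category $\Gr_{g,S}$ of stable graphs is the contraction of a forest followed by an isomorphism.

The cones $\sigma_G=\R_{>0}^{E(G)}$ glue to the $d$-dimensional orbifold $\Mt_{g,n}$. It is a classifying space for the group $\Gamma_{g,n}$ of homotopy classes of self-equivalences of a graph relative to its legs \cite{CV,Ha}. In particular $\Gamma_{g,1}=\Aut(F_g)$. Replacing vertices by metric trees gives a chart
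\[
\sigma_G\times\prod_v\Mt_{0,H(v)}
\]
around $\sigma_G$. Choose four distinct half-edges $a,b,a',b'$ at a vertex. Alternatively, choose an edge, two further half-edges $a,a'$ at one end, and two further half-edges $b,b'$ at the other. The associated \emph{cross ratio} is the signed length of the overlap of the paths from $a$ to $b$ and from $a'$ to $b'$, taken in the universal cover.

\begin{definition}\label{def:coh}
As in \cite{CGM}, let $\Aff$ be the sheaf of groups generated by constants and cross ratios. Let $\F^p$ be the sheaf spanned over $\Q$ by wedge products of $p$ differentials of cross ratios, where forms that agree on every cone are identified. The \textbf{tropical cohomology} is $H^{p,q}(\Mt_{g,n})=H^q(\Mt_{g,n},\F^p)$.
\end{definition}

We write $\F^p(G)$ for the stalk along $\sigma_G$ and $\F_p(G)$ for its dual.

\subsection{Local models}\label{ss:local}
Let $\M_G=\prod_v\M_{0,H(v)}$. Each edge $\{h,h'\}$ determines a line bundle $T_h\otimes T_{h'}$ on $\M_G$, the product of the two tangent lines. Let $P_G\to\M_G$ be the associated $(\C^*)^{E(G)}$-bundle. Let $\vec P_G$ record, in addition, a nonzero tangent vector at each leg. Smoothing nodes associates to a morphism $G'\to G$ a homotopy class of maps $P_{G'}\to P_G$, and likewise for $\vec P$.

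\begin{lemma}\label{lem:local}
The charts of $\Mt_{g,n}$ are locally Bergman fans, and $\F^*(G)\cong H^*(P_G;\Q)$ as rings, naturally in $G$.
\end{lemma}

\begin{proof}
Choose one cross ratio for each edge. It differs from the edge length by a piecewise linear function on $\prod_v\Mt_{0,H(v)}$, and two choices differ by vertex cross ratios. The germ of the chart is therefore identified, with its affine structure, with a germ of $\R^{E(G)}\times\prod_v\Mt_{0,H(v)}$.

Each cross ratio $\xi$ is the tropicalization of a unit $u_\xi$ on $P_G$. At a vertex this is the classical cross ratio. At an edge, take coordinates $z,w$ vanishing at the two branches of the node, and let $t=zw$ be the smoothing parameter. Then
\[
u_\xi=t\,\bigl(z(a)^{-1}-z(a')^{-1}\bigr)\bigl(w(b)^{-1}-w(b')^{-1}\bigr),
\]
the leading term of a classical cross ratio on the smoothed curve. The chosen units identify $P_G$ with $(\C^*)^{E(G)}\times\M_G$. This is the complement of a hyperplane arrangement, and the fan above is its Bergman fan. By \cite{Zh}, the rule $d\xi\mapsto d\log u_\xi/2\pi i$ identifies the ring of tropical forms with its cohomology.

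Under $P_{G'}\to P_G$ the class of a unit pulls back to the class of its leading term. This proves naturality in degree one, and both rings are generated in that degree.
\end{proof}

Tropical Poincar\'e duality \cite{JRS} is a local statement, so it holds rationally for orbifolds. Thus cap product with the fundamental class gives
\begin{equation}\label{eq:PD}
H^{p,q}(\Mt_{g,n})\cong H^{\BM}_{d-q}(\Mt_{g,n};\F_{d-p}).
\end{equation}
A tropical cycle $\sum w_G\sigma_G$ of codimension $p$ defines a class in $H^{p,p}$: give $\sigma_G$ the coefficient $w_G$ times the wedge product of its edge directions.

\section{Comparison with handlebody groups}\label{sec:comp}

We now assemble the spaces $P_G$ into a classifying space for $\Hb_{g,n}$.

\subsection{The tropicalization map}\label{ss:tau}
Let $R\subset\Mbar_{g,n}$ be the closed locus of curves with only rational components. Its strata are the $[\M_G/\Aut G]$, and $\dim\M_G$ is the codimension of $\sigma_G$. Let $\rho\colon\widehat\M\to\Mbar_{g,n}$ be the real oriented blow-up of the boundary, a compact orbifold with corners. The open face over the stratum of $G$ is $[Y_G/\Aut G]$, where $Y_G=P_G/\R_{>0}^{E(G)}$.

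Choose compatible collars of the faces, with coordinates $r_e\in[0,1)$. Let $\U\subset\M_{g,n}$ be the interior part of the union of the collars of the faces over $R$.

\begin{theorem}[Giansiracusa \cite{Gi}, Hainaut--Petersen \cite{HP}]
The orbifold $\U\simeq\rho^{-1}(R)$ is a classifying space for $\Hb_{g,n}$. Its inclusion in $\M_{g,n}$ induces restriction of mapping classes to the boundary surface.
\end{theorem}

Giving the edge $e$ the length $-\log r_e$ defines a proper map $\tau\colon\U\to\Mt_{g,n}$. In charts, $\tau$ is a product over $\sigma_G$ whose fiber is a compact core of $Y_G$, and the preimage of the star of $\sigma_G$ retracts onto this fiber. Lemma \ref{lem:local} gives $R^p\tau_*\Q=\F^p$, and hence a multiplicative spectral sequence
\begin{equation}\label{eq:Leray}
H^{p,q}(\Mt_{g,n})\Longrightarrow H^{p+q}(\Hb_{g,n};\Q).
\end{equation}

\subsection{Weights}
Let $j\colon\M_{g,n}\to\Mbar_{g,n}$ be the inclusion. Then $H^*(\U)=H^*(R,Rj_*\Q|_R)$ has a mixed Hodge structure, and restriction from $\Mbar_{g,n}$ respects it \cite{DS}. We use the classes $\kappa_i=\pi_*\psi_{n+1}^{i+1}$, where $\pi$ forgets the last point.

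\begin{theorem}\label{thm:comparison}
The spectral sequence \eqref{eq:Leray} degenerates and gives a ring isomorphism $H^{p,q}(\Mt_{g,n})\cong\gr^W_{2p}H^{p+q}(\Hb_{g,n};\Q)$. The restriction of $\alpha\in H^{2p}(\Mbar_{g,n})$ corresponds to the tropical cycle of codimension $p$ with weights $w_G=\int_{\Mbar_G}\alpha$. In particular, $\psi_j$ corresponds to $\Psi_j$ and $\kappa_i$ to $W_{i+3}$.
\end{theorem}

\begin{proof}
Filtering $\U$ by the preimages of the skeleta gives the Borel--Moore spectral sequence of $\tau$. Its second page is the right side of \eqref{eq:PD}, and it is a module over \eqref{eq:Leray}. Over the maximal cones $\tau$ is a bundle of $d$-dimensional tori, so $[\U]$ is detected by the tropical fundamental class. By \eqref{eq:PD}, cap product with $[\U]$ identifies the two spectral sequences from the second page on.

Let $R_q$ be the union of the strata of $R$ of dimension at most $q$. The preimage under $\tau$ of the cones of codimension at most $q$ is a deleted regular neighborhood of $R_q$. By Poincar\'e duality on $\U$, our spectral sequence is therefore that of the filtration of $R$ by the $R_q$, with coefficients in $Rj_*\Q$. This is a spectral sequence of mixed Hodge structures, with
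\[
E_1^{q,p}=\bigoplus_{\dim\M_G=q}H^{p+q}_c(Y_G)^{\Aut G}.
\]
The group $H^a_c(\M_G)$ is pure of weight $2(a-q)$, since $\M_G$ is an arrangement complement. The sheaf $R^bj_*\Q$ is constant of weight $2b$ on $\M_G$. So $E_1^{q,p}$ is pure of weight $2p$. All differentials after the first change $p$ and must vanish, and the resulting filtration is the weight filtration.

For dimension reasons, $\alpha|_R$ lifts to $H^{2p}(R,R_{p-1})$. For a stratum of dimension $p$, its image in $H^{2p}_c(\M_G)$ is $w_G$ times the class of a point. The pull-back to $Y_G$ is Poincar\'e dual to $w_G$ times a torus fiber. By Lemma \ref{lem:local} this fiber is the wedge product of the edge directions, which proves the second statement.

Finally, the restriction of $\kappa_i$ to $\Mbar_G$ is the sum of the classes $\kappa_i$ of the vertices. The last statement follows from $\int_{\Mbar_{0,i+3}}\kappa_i=1$ and $\int_{\Mbar_{0,4}}\psi_j=1$.
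\end{proof}

\section{The graph complex}\label{sec:graph}

In this section we resolve the coefficient system $G\mapsto H_*(\vec P_G)$ and study a single vertex of the resolution. Complexes are homologically graded and carry a second grading, from now on called \emph{weight}. It is the tropical index $p$. The Koszul sign rule is in force, and operads are taken without identity element.

\subsection{A resolution}
For $|S|\geq3$, let $\BV(S)$ be the homology of the space of genus zero curves with marked points and nonzero tangent vectors indexed by $S$. For $|S|=2$, let $\BV(S)=\Q\Delta$, where $\Delta$ has degree one and acts by rotating a tangent vector. Exchanging the two legs fixes $\Delta$. Gluing makes $\BV$ a cyclic operad, whose underlying operad is the Batalin--Vilkovisky operad \cite{Ge}. We set weight equal to degree. The weight zero part is the commutative operad $\Com$.

Choose a minimal model $O\to\BV$. Thus $O$ is the free cyclic operad on a collection $X$, with decomposable differential, and $O\to\BV$ is a quasi-isomorphism. The quantity $\text{weight}+|S|-2$ is positive and additive under gluing, so $O$ is constructed by the usual induction on it, adjoining generators equivariantly. The underlying operad of $O$ is a minimal model of the underlying operad of $\BV$.

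Write $X=X_0\oplus X_+$ for the parts of weight zero and of positive weight. Then $X_0$ generates the minimal model of $\Com$. In particular $X_0(S)$ lies in degree $|S|-3$, and the only generator of degree zero is the trivalent product.

\begin{definition}\label{def:GC}
Let $\GC(g,S)$ be the complex of connected graphs of genus $g$ with legs $S$, in which each vertex $v$ has valence at least two and is decorated by $X(H(v))$, taken modulo isomorphisms. The differential applies that of $O$ at each vertex. A vertex is \textbf{ordinary} if it is decorated by $X_0$, and \textbf{special} if it is decorated by $X_+$.
\end{definition}

\begin{lemma}\label{lem:resolution}
The weight $p$ part of $H_{p+q}(\GC(g,S))$ is $H_q(\Gr_{g,S};H_p(\vec P_G))$. In weight zero this is $H_q(\Gamma_{g,S};\Q)$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Q\oplus O(2)$, an algebra with anti-involution. For a stable graph $G$, let $O[G]$ be the tensor product of the $O(H(v))$, balanced over $\Lambda$ along each edge. Define $\BV[G]$ in the same way over $\Q[\Delta]/\Delta^2$. Both are functors on $\Gr_{g,S}$.

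The tangent line bundles on $\M_{0,T}$ are trivial. Hence $\BV(T)$ is free over $(\Q[\Delta]/\Delta^2)^{\otimes T}$ for $|T|\geq 3$, and $\BV[G]=H_*(\vec P_G)$. Likewise $O(T)$ is bounded below and free as a graded $\Lambda^{\otimes T}$-module. It follows that $O[G]\to\BV[G]$ is a quasi-isomorphism.

Let $D(G')$ be the space of decorations of the vertices of $G'$ by $X$, and of its edges and legs by $\Lambda$. Ignoring differentials,
\[
O[G]=\bigoplus_{[G']}\Q[\operatorname{Hom}(G',G)]\otimes_{\Aut G'}D(G').
\]
So $O[-]$ is a bounded below complex of projective functors, and its colimit is $\GC(g,S)$. In weight $p$ its only homology is $H_p(\vec P_G)$, in degree $p$. The lemma follows.
\end{proof}

Take $S=\{0\}$. \emph{Stabilization} inserts a trivalent vertex on the leg $0$ and attaches to it an edge ending in a loop, both new vertices being ordinary. Let $\GC_\infty=\varinjlim_g\GC(g,\{0\})$.

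\begin{corollary}\label{cor:bound}
We have $\dim\varinjlim_gH_k(\Hb^1_g;\Q)\leq\dim H_k(\GC_\infty)$.
\end{corollary}

\begin{proof}
Adding a tangent direction at the marked point in \S\ref{ss:tau} gives a classifying space for $\Hb^1_g$. It is the homotopy colimit over $\Gr_{g,\{0\}}$ of the closed faces, which now have the homotopy types $\vec P_G$. Gluing on a fixed framed nodal curve, dual to the graph used in stabilization, is natural in $G$ and induces $\Hb^1_g\to\Hb^1_{g+1}$. Take the limit of the homology spectral sequences and apply Lemma \ref{lem:resolution}.
\end{proof}

\subsection{One special vertex}
By a \emph{module} we mean a covariant functor $N$ from finite sets and surjections to graded vector spaces. For example, a nonunital commutative algebra $B$ gives the module $S\mapsto B^{\otimes S}$.

Let $x\in X_+(S)$. In its differential, keep the trees with exactly one special vertex, and map their ordinary parts to $\Com$. The result is a sum of terms $x_f\circ f$. Here $f\colon S\to S'$ is a surjection recording which legs are multiplied together, and $x_f\in X_+(S')$.

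\begin{definition}\label{def:M}
For a module $N$, let
\[
\LM(N)=\bigoplus_{m\geq2}\bigl(X_+(m)\otimes N(m)\bigr)_{S_m},\qquad \partial(x\otimes y)=\sum x_f\otimes f_*y .
\]
\end{definition}

The functor $\LM$ is exact and commutes with direct sums. We compute with a rooted version of it. Let $B$ be a nonunital commutative algebra, $B_+$ its unitalization, and $J$ a $B_+$-module. Set
\[
K(B,J)=\LM\Bigl(S\mapsto\bigoplus_{s\in S}J\otimes B^{\otimes S\smallsetminus s}\Bigr)=\bigoplus_{r\geq1}\bigl(X_+(r+1)\otimes J\otimes B^{\otimes r}\bigr)_{S_r}.
\]
This complex does not involve the cyclic structure. It is the positive weight part of the cotangent complex of the operad $\BV$, with coefficients on which $\BV$ acts through $\Com$. Up to quasi-isomorphism, it may therefore be computed from any weight graded cofibrant resolution of that operad.

We use the Koszul resolution of \cite{GTV}. Its generators, evaluated on a vector space $B$, form the space
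\begin{equation}\label{eq:GTV}
\Q[\delta]\otimes\Sym^{\geq1}\bigl(\Lie^c(B[1])[1]\bigr)[-3],
\end{equation}
with the summand $\delta^0\otimes B$ removed. Here $\Lie^c$ is the cofree conilpotent Lie coalgebra, $[1]$ raises degrees by one, and $\deg\delta=2$. The summand $\delta^a\Sym^j$ has weight $a+j-1$. The linear part of the differential lowers $a$ by one and applies the cobracket to one Lie factor. The quadratic part is the decomposition in the Koszul dual of the Gerstenhaber operad, with the power of $\delta$ distributed over the two factors.

\begin{lemma}\label{lem:K}
\begin{enumerate}
\item Let $B=\Q\epsilon\times B'$ with $\epsilon^2=\epsilon$, and assume $\epsilon J=0$. Then $K(B',J)\to K(B,J)$ is a quasi-isomorphism.
\item The complex $K(\Q\epsilon,\Q\epsilon)$ is acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter by the power of $\delta$; this filtration is finite in each weight. The remaining differential splits off one binary product. For each power of $\delta$, it is the differential of the chain complex of $B$ as a Gerstenhaber algebra with zero bracket, with coefficients in $J$. That is, it acts by the Harrison differential on each Lie factor; compare \cite{Fr}. Up to shifts, the graded pieces are thus
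\[
J\otimes_{B_+}\Sym^j_{B_+}(L[2]),\quad j\geq1,\qquad\text{where}\quad L=B_+\otimes\Lie^c(B[1])[-1].
\]
The Harrison complex $L$ is a bounded below complex of free modules, and in characteristic zero it represents the cotangent complex of $B_+$ \cite{Qu}.

In (1), $B_+\cong\Q\times B'_+$ and $J$ is a module over the second factor. The projection to that factor is a localization, so it induces a quasi-isomorphism on each graded piece. It is left inverse to the inclusion of $B'$. In (2), $B_+\cong\Q\times\Q$ is \'etale, so $L$ is contractible.
\end{proof}

For a module $N$, define $N^+(S)=\bigoplus_{T\subseteq S}N(T)$. A surjection $f$ maps the summand $T$ to the summand $f(T)$ if $T$ is a union of fibers, and to zero otherwise. We picture the elements of $S\smallsetminus T$ as labelled by $\epsilon$. If $N$ comes from an algebra $B'$, then $N^+$ comes from $\Q\epsilon\times B'$. The terms with $\varnothing\neq T\neq S$ form a direct summand $N^{\mathrm{mix}}$.

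\begin{proposition}\label{prop:local}
For every module $N$, the complex $\LM(N^{\mathrm{mix}})$ is acyclic.
\end{proposition}

\begin{proof}
By exactness we may resolve $N$ by sums of representable modules. So assume that $N$ is represented by a nonempty set $I$. Then $N(T)$ is the multilinear part of the $T$-th tensor power of the free nonunital commutative algebra on $I$.

Choose $i\in I$, and regard the tensor factor containing $i$ as the root. Let $B'$ be the free nonunital commutative algebra on $I\smallsetminus i$, and let $J=B'_+\cdot i$, with $\epsilon J=0$. The inclusion
\[
\LM(N)\longrightarrow\LM(N^+)=\LM(N)\oplus\LM(N^{\mathrm{mix}})
\]
is the multilinear part of $K(B',J)\to K(\Q\epsilon\times B',J)$. It is a quasi-isomorphism by Lemma \ref{lem:K}(1).
\end{proof}

\begin{proposition}\label{prop:point}
Let $\underline\Q$ be the constant module. In odd weight, $\LM(\underline\Q)$ is acyclic. In even weight $p$, its homology has dimension at most one and lies in degree $2p$.
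\end{proposition}

\begin{proof}
The generators of a minimal model are the homology of the generators of any quasi-free resolution under the linear differential; see \cite{DV} for this operad. So $\bigoplus_rX(r+1)_{S_r}$ is the homology of \eqref{eq:GTV} for $B=\Q$.

In this case $\Lie^c(B[1])[1]$ has a basis $y,z$ of degrees two and three. For $a\geq1$, the linear differential sends $\delta^ay^bz$ to a nonzero multiple of $\delta^{a-1}y^{b+2}$. In weight $p\geq1$ exactly two classes remain:
\[
\mu_p=y^pz\ \text{ in degree }2p,\qquad \delta_p=\delta^py\ \text{ in degree }2p-1 .
\]
They form a basis of the weight $p$ part of $K(\Q\epsilon,\Q\epsilon)$. By Lemma \ref{lem:K}(2), $\partial\mu_p$ is a nonzero multiple of $\delta_p$. Forgetting the root gives a surjection of complexes $K(\Q\epsilon,\Q\epsilon)\to\LM(\underline\Q)$.

The class $\delta_p$ spans the weight $p$ part of $X(2)$. The algebra $\Lambda$ is the minimal model of $\Q[\Delta]/\Delta^2$, so after rescaling, the differential of $\delta_p$ in $O$ is $\sum_{a+b=p}\delta_a\delta_b$. Suppose that exchanging the legs multiplies $\delta_p$ by $s_p$. This exchange reverses products, and the $\delta_a$ have odd degree. Hence $s_{a+b}=-s_as_b$. Since $s_1=1$, we get $s_p=(-1)^{p-1}$.

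For odd $p$, the image of $\delta_p$ in $\LM(\underline\Q)$ is therefore nonzero, and it cancels against $\mu_p$. For even $p$ it is zero, and only $\mu_p$ can remain.
\end{proof}

\begin{example}
The generator $\mu_1$ is four-valent, and its differential is the lantern relation: the three interior twists minus the four boundary twists. In $\LM(\underline\Q)$ this becomes $(3-4)\delta_1$.
\end{example}

\section{Splitting off the stable component}\label{sec:split}

This section bounds the homology of $\GC_\infty$. Let $\Sigma=\Sym(\LM(\underline\Q))$ be the free graded commutative algebra on the complex of Proposition \ref{prop:point}.

\subsection{Ordinary graphs}\label{ss:ordinary}
Deleting the special vertices of a graph leaves a possibly disconnected ordinary graph. Its legs are the half-edges of the deleted vertices and the original legs. Some components may be bare edges. By Lemma \ref{lem:resolution}, the homology of the complex of such graphs with legs $S$ is
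\[
A(S)=\bigoplus_{\text{partitions of }S}\ \bigotimes_{\text{blocks }T}\ \bigoplus_hH_*(\Gamma_{h,T};\Q).
\]
Here $(h,|T|)=(0,1)$ is omitted, and $(0,2)$ contributes a copy of $\Q$ for the bare edge. Joining legs by trivalent trees makes $A$ a module, since on homology the shape of the trees is irrelevant. Disjoint union gives a compatible commutative product $A(S)\otimes A(S')\to A(S\sqcup S')$. For a class $c$ on a single component, let $\aug(c)\in\Q$ be its image under the augmentation $H_*(\Gamma_{h,T};\Q)\to\Q$.

Now add the leg $0$ and stabilize. We call the component containing this leg the \emph{main component}.

\begin{theorem}[Hatcher--Vogtmann \cite{HV}, Galatius \cite{Ga}]
For $T\neq\varnothing$, the limit $\varinjlim_hH_*(\Gamma_{h,T};\Q)$ is $\Q$, in degree zero.
\end{theorem}

In the limit, $A(S\sqcup\{0\})$ therefore becomes
\[
A^\bullet(S)=\bigoplus_{T\subseteq S}A(T),
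\]
where $T$ is the set of legs off the main component. The module structure is as follows. Joining two legs in $T$ acts as in $A$. Joining two legs of the main component does nothing. Joining a leg of a component $c$ to the main component absorbs $c$ into it and multiplies by $\aug(c)$. Only the last rule distinguishes $A^\bullet$ from $A^+$.

Define a multiplicative map $\phi\colon A\to A^+$ by setting
\[
\phi(c)=c+\aug(c)\,\epsilon^{\otimes T}
\]
on a component $c$ with legs $T$. Define $\Phi\colon A^\bullet\to A^+$ by labelling the legs of the main component with $\epsilon$ and applying $\phi$ to the other components.

\begin{lemma}\label{lem:Phi}
The map $\phi$ is a morphism of modules, and $\Phi$ is an isomorphism of modules. Moreover $\Phi(xa)=\Phi(x)\phi(a)$ for $x\in A^\bullet$ and $a\in A$.
\end{lemma}

\begin{proof}
It suffices to consider joining two legs. In $A^+$, joining a leg labelled $\epsilon$ to an unlabelled leg gives zero.

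If the legs lie on distinct components $c,c'$, neither of them main, the cross terms of $\phi(c)\phi(c')$ vanish. What remains is the glued component plus $\aug(c)\aug(c')$ times a power of $\epsilon$. This is $\phi$ of the glued component. If both legs lie on $c$, we use that gluing preserves the augmentation. If one lies on $c$ and one on the main component, only the term $\aug(c)\epsilon^{\otimes T}$ survives, as required. Two legs of the main component give $\epsilon^2=\epsilon$.

Finally, $\Phi$ is the identity plus terms that make $T$ smaller, so it is bijective. The last formula holds by definition.
\end{proof}

\subsection{Cancellation}
For a module $N$, apply $\LM$ in each variable to $(S_1,\dots,S_k)\mapsto N(S_1\sqcup\dots\sqcup S_k)$. Take coinvariants for permutations of the variables, and sum over $k\geq0$. Call the resulting complex $\ZZ(N)$. It describes any number of special vertices attached to an element of $N$.

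Under disjoint union, $Z=\ZZ(A)$ is a commutative dg algebra with weight zero part $\Q$, and $\ZZ(A^\bullet)$ is a dg module over it. Let $C\subset\ZZ(A^\bullet)$ be spanned by the terms in which the whole graph, special vertices included, is connected. The differential preserves the components of the whole graph. Separating the one that contains the leg $0$ gives
\begin{equation}\label{eq:connected}
\ZZ(A^\bullet)=C\otimes Z.
\end{equation}

\begin{lemma}\label{lem:filter}
We have $\dim H_k(\GC_\infty)\leq\dim H_k(C)$.
\end{lemma}

\begin{proof}
Fix the weight $p$. A graph has at most $p$ special vertices, and the differential does not decrease their number. Pass to the associated graded complex for this number.

Next filter by the total degree of the decorations of the special vertices. This filtration is finite in each degree. On its graded pieces the differential acts on ordinary vertices only, so the first page is $C$. The next differential comes from terms in which a special vertex loses exactly one degree. In such terms all new ordinary vertices have degree zero, so they form trivalent trees joining legs. This is the differential of $C$.
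\end{proof}

\begin{theorem}\label{thm:split}
There is an isomorphism $H_*(C)\cong H_*(\Sigma)$ preserving degree and weight.
\end{theorem}

\begin{proof}
By \eqref{eq:connected} and Lemma \ref{lem:Phi}, $C\otimes Z\cong\ZZ(A^+)$. In $\ZZ(A^+)$ a special vertex has all, none, or some but not all of its legs labelled $\epsilon$. The differential preserves these three types.

The summand in which some vertex has the third type is acyclic. Indeed, before taking coinvariants, single out such a vertex, filter by the degree of the other special vertices, and apply Proposition \ref{prop:local}. In the complementary summand, vertices of the first type contribute $\Sigma$ and those of the second type contribute $Z$. Projection onto it is thus a quasi-isomorphism of dg algebras $\ZZ(A^+)\to\Sigma\otimes Z$.

Let $\varphi\colon Z\to\Sigma\otimes Z$ be the algebra map induced by $\phi$ and this projection. We have obtained a quasi-isomorphism of dg $Z$-modules
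\[
C\otimes Z\longrightarrow\Sigma\otimes Z,
\]
where $Z$ acts on the target through $\varphi$.

Modulo terms of positive weight in $\Sigma$, we have $\varphi(z)=1\otimes z$. Hence $s\otimes z\mapsto s\,\varphi(z)$ is an automorphism of $\Sigma\otimes Z$, and it carries the standard $Z$-action to the action through $\varphi$. Taking homology gives an isomorphism of free $H_*(Z)$-modules
\[
H_*(C)\otimes H_*(Z)\cong H_*(\Sigma)\otimes H_*(Z).
\]
Dividing by the ideal of elements of positive weight in $H_*(Z)$ proves the theorem.
\end{proof}

\begin{corollary}\label{cor:upper}
The dimension of $\varinjlim_gH_k(\Hb_g^1;\Q)$ is at most that of the degree $k$ part of a polynomial ring with one generator in each of the degrees $4,8,12,\dots$.
\end{corollary}

\begin{proof}
We have $H_*(\Sigma)=\Sym H_*(\LM(\underline\Q))$. Combine Corollary \ref{cor:bound}, Lemma \ref{lem:filter}, Theorem \ref{thm:split} and Proposition \ref{prop:point}.
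\end{proof}

\section{The stable cohomology}\label{sec:stable}

It remains to see that the bound is attained and to return to finite genus.

\subsection{Handlebody groups}

\begin{theorem}[Hatcher--Wahl \cite{HW}]\label{thm:HW}
If $g\geq2k+4$, the stabilization $\Hb^1_g\to\Hb^1_{g+1}$ and the forgetful maps $\Hb^n_g\to\Hb_g$ induce isomorphisms on integral homology in degrees at most $k$.
\end{theorem}

The next argument follows Uemura's proof \cite{Ue} of the corresponding fact for surfaces.

\begin{lemma}\label{lem:independent}
The map $\Q[\kappa_2,\kappa_4,\dots]\to H^*(\Hb_g;\Q)$ is injective in degrees $k$ with $g\geq2k+4$.
\end{lemma}

\begin{proof}
Let $f$ be a polynomial with integer coefficients, homogeneous of degree $k>0$, in the kernel. The integral $\kappa$ classes are compatible with the maps of Theorem \ref{thm:HW}. So a single integer $m>0$ satisfies $mf(\kappa_2,\kappa_4,\dots)=0$ in $H^k(\Hb_h;\Z)$ for all $h\geq2k+4$.

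Choose positive integers $a_1,\dots,a_r$ with $r\geq 2$, and a large prime $\ell$. There is a $\Z/\ell$-cover of the three-ball, branched along $r$ unknotted and unlinked arcs, in which the generator rotates about the $j$-th arc by $2\pi a_j/\ell$. This cover is a handlebody of genus $(\ell-1)(r-1)$. On its boundary the fixed points have tangent weights $\pm a_1,\dots,\pm a_r$, and the action is free elsewhere.

Let $u$ be the standard generator of $H^2(\Z/\ell;\Z)$. By the fixed point formula \cite{KU}, $\kappa_i$ restricts to $(-1)^{i+1}\sum_ww^iu^i$, the sum being over the tangent weights. Hence $\ell$ divides
\[
f\Bigl(-2\sum_ja_j^2,\,-2\sum_ja_j^4,\,\dots\Bigr).
\]
This holds for all large $\ell$, so the integer is zero. The power sums that occur are algebraically independent for large $r$, and therefore $f=0$.
\end{proof}

\begin{theorem}\label{thm:handlebody}
The map $\Q[\psi_1,\dots,\psi_n,\kappa_2,\kappa_4,\dots]\to H^*(\Hb_{g,n};\Q)$ is an isomorphism in degrees $k$ with $g\geq2k+4$. In this range $\kappa_i=\sum_j\psi_j^i$ for odd $i$.
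\end{theorem}

\begin{proof}
For $n=0$, combine Corollary \ref{cor:upper}, Theorem \ref{thm:HW} and Lemma \ref{lem:independent}. The odd $\kappa$ classes then lie in vanishing groups.

In general the cotangent lines give a fibration $B\Hb^n_g\to B\Hb_{g,n}\to(\C P^\infty)^n$. By Theorem \ref{thm:HW}, the classes pulled back from $\Hb_g$ restrict isomorphically to the fiber in degrees at most $k$. The Leray--Hirsch argument gives
\[
H^*(\Hb_{g,n};\Q)=H^*(\Hb_g;\Q)[\psi_1,\dots,\psi_n]
\]
in those degrees. On $\M_{g,n}$, the class $\kappa_i$ is the pull-back of $\kappa_i$ from $\M_g$ plus $\sum_j\psi_j^i$. Both claims follow.
\end{proof}

\subsection{Tropical curves}

\begin{theorem}\label{thm:tropical}
In bidegrees $(p,q)$ with $g\geq2(p+q)+4$, the ring $H^{*,*}(\Mt_{g,n})$ is freely generated by $\Psi_1,\dots,\Psi_n$ and $W_5,W_7,\dots$. In this range $W_m=\sum_j\Psi_j^{m-3}$ for even $m$.
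\end{theorem}

\begin{proof}
By Theorem \ref{thm:handlebody}, every class in $H^{p+q}(\Hb_{g,n};\Q)$ is restricted from $\Mbar_{g,n}$. This group is therefore pure of Hodge weight $p+q$. By Theorem \ref{thm:comparison}, $H^{p,q}=0$ for $p\neq q$, and $H^{p,p}\cong H^{2p}(\Hb_{g,n};\Q)$ compatibly with products. That isomorphism sends $\Psi_j$ to $\psi_j$ and $W_{i+3}$ to $\kappa_i$.
\end{proof}

\begin{corollary}\label{cor:pic}
Let $g\geq8$, and let $\Pic(\Mt_{g,n})=H^1(\Mt_{g,n},\Aff)$ be the group of tropical line bundles. The first Chern class identifies $\Pic(\Mt_{g,n})\otimes\Q$ with $\bigoplus_j\Q\Psi_j$. In particular, every line bundle on $\Mt_g$ is torsion, and the rational Picard group of the universal curve $\Mt_{g,1}$ is generated by the relative canonical divisor $\Psi_1$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:tropical}, $H^1(\Mt_{g,n};\R)=H^2(\Mt_{g,n};\R)=0$. Hence $\Pic(\Mt_{g,n})\cong H^1(\Mt_{g,n},\Aff/\R)$. The orbifold has finitely many cones, each with finite automorphism group, so tensoring with $\Q$ gives $H^{1,1}$. Now apply Theorem \ref{thm:tropical} again.
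\end{proof}

\end{document}
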